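\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}
\newtheorem{xpar}[subsubsection]{}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbf Z}\newcommand{\QQ}{\mathbf Q}\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}\newcommand{\PP}{\mathbf P}\newcommand{\LL}{\mathbf L}
\newcommand{\Aff}{\mathbf A}\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\kk}{\mathbf k}\newcommand{\VV}{\mathbf V}\newcommand{\HH}{\mathbf H}
\newcommand{\sO}{\mathscr O}\newcommand{\sM}{\mathscr M}\newcommand{\sX}{\mathscr X}
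\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}\newcommand{\sK}{\mathsf K}
\newcommand{\mot}{\mathrm{mot}}\newcommand{\tg}{\mathrm{top}}\newcommand{\rel}{\mathrm{rel}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}\DeclareMathOperator{\Crit}{Crit}

\begin{document}

\title[The monodromy conjecture with multiplicities]{The strong motivic monodromy conjecture with multiplicities for non-degenerate hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a polynomial in any number of variables that is non-degenerate with respect to its Newton polyhedron. We prove that the order of every pole of the motivic zeta function of $f$ at the origin is at most its multiplicity as a root of the local Bernstein--Sato polynomial. In particular, the product of that polynomial and the local topological zeta function is a polynomial. The proof places an explicit combinatorial quantity between the two numbers. The resulting bound on pole orders contains Quek's theorem on $B_1$-facets with consistent base directions.
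\end{abstract}

\maketitle

\section{Introduction}

Fix a subfield $\kk\subset\CC$ and a non-zero polynomial $f=\sum_a c_ax^a\in\kk[x_1,\dots,x_n]$ with $f(0)=0$. Its Newton polyhedron $\Gamma(f)$ is the convex hull of the sets $a+\RR^n_{\ge0}$ with $c_a\ne0$. For a face $\varsigma$ we put $f_\varsigma=\sum_{a\in\varsigma}c_ax^a$. We assume throughout that $f$ is {\sffamily non-degenerate}: the scheme $\{f_\varsigma=0\}\subset\Gm^n$ is smooth for each compact face $\varsigma$.

Quek \cite[Theorem A]{Que} showed that certain facets of $\Gamma(f)$ can be ignored when listing candidate poles of the motivic zeta function of $f$. We replace his theorem by a bound on the \emph{order} of every pole (Theorem~\ref{T:A}). We then show that the same quantity bounds from below the multiplicities of the roots of the Bernstein--Sato polynomial (Theorem~\ref{T:B}). Together they give:

\begin{theorem*}[$=$ Theorem~\ref{T:C}]
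The strong motivic monodromy conjecture holds at the origin, with multiplicities, for every non-degenerate polynomial in any number of variables.
\end{theorem*}

\subsection{Aims, context, and results}

\begin{xpar}[Conventions]
Write $[n]=\{1,\dots,n\}$. For $u\in\RR^n_{\ge0}$, put $|u|=\sum u_i$ and $\varphi(u)=\min_{a\in\Gamma(f)}a\cdot u$. A facet $\tau$ has a primitive inner normal $u_\tau$, and we set $N_\tau=\varphi(u_\tau)$ and $\nu_\tau=|u_\tau|$. Let $\cF$ be the set of facets with $N_\tau>0$. The candidate pole of $\tau\in\cF$ is $-\alpha_\tau$, where $\alpha_\tau=\nu_\tau/N_\tau$.

Let $\sM_\kk$ be the Grothendieck ring of $\kk$-varieties with $\LL=[\Aff^1]$ inverted, let $\sM_\kk^{\hat\mu}$ be its $\hat\mu$-equivariant version, and put $T=\LL^{-s}$. We write $Z_\mot\in\sM_\kk[[T]]$ and $Z_\mot^{\hat\mu}\in\sM_\kk^{\hat\mu}[[T]]$ for the na\"ive and the monodromic motivic zeta functions of $f$ at the origin \cite{DL01}, and $Z_\tg(s)$ for the topological one \cite{DL92}. The local Bernstein--Sato polynomial $b_{f,0}(s)$ is the monic polynomial of least degree such that
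\begin{equation}\label{E:b}
b_{f,0}(s)f^s=P(s)f^{s+1}
\end{equation}
for some differential operator $P(s)$ that is polynomial in $s$ and has coefficients in $\sO_{\Aff^n,0}$. Its roots are negative rational numbers \cite{Kas}, and $b_{f,0}(s)=(s+1)\tilde b(s)$ for a polynomial $\tilde b$.
\end{xpar}

\begin{xpar}[The conjecture]
The monodromy conjecture of Igusa and Denef--Loeser has three forms of increasing strength. The first says that each pole $s_\circ$ gives a monodromy eigenvalue $\exp(2\pi\sqrt{-1}s_\circ)$ near the origin. The second says that $s_\circ$ is a root of $b_{f,0}$. The third says that the order of the pole is at most the multiplicity of the root. For the topological zeta function this means that $b_{f,0}(s)Z_\tg(s)$ is a polynomial, cf.\ \cite[\S3.3]{DL92}. This paper is about the third form.
\end{xpar}

\begin{xpar}[Earlier work]
Loeser proved the conjecture for plane curves \cite{Loe88}, and he obtained roots of $b_{f,0}$ for non-degenerate $f$ under a non-resonance condition \cite{Loe90}. Without that condition, the eigenvalue form for non-degenerate $f$ was proved for $n=3$ by Lemahieu--Van Proeyen \cite{LV} and Bories--Veys \cite{BV}, and again by Quek \cite{Que}. Esterov--Lemahieu--Takeuchi \cite{ELT} treated $Z_\tg$ for $n=4$ (see also \cite{Sel}). Larson--Payne--Stapledon \cite{LPS} proved the motivic eigenvalue form for simplicial Newton polyhedra in all dimensions.

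For poles of the maximal order $n$, see \cite{MTV,NX}. Esterov \cite{Est} recently showed, for arbitrary $f$, that poles of order $n-1$ are roots of $b_{f,0}$.
\end{xpar}

\begin{xpar}
Quek works with fans in $\RR^n$. We work one dimension higher, with the cone
\[
\sigma(f)=\{(u,h)\in\RR^n_{\ge0}\times\RR\;:\;0\le h\le\varphi(u)\}.
\]
Its extremal rays are spanned by the standard vectors $e_1,\dots,e_n$, placed at height $h=0$, and by the vectors $w_\tau=(u_\tau,N_\tau)$ for $\tau\in\cF$. We call these vectors the {\sffamily generators}. Each $a\in\Gamma(f)$ gives a linear form $\ell_a(u,h)=a\cdot u-h$, which is non-negative on $\sigma(f)$.

A {\sffamily triangulation} $\cT$ is a simplicial fan with support $\sigma(f)$ and no further rays. We write $\kappa(I,J)$ for the cone spanned by the $e_i$ with $i\in I$ and the $w_\tau$ with $\tau\in J$. A cone is {\sffamily interior} if it meets the interior of $\sigma(f)$.
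\end{xpar}

\begin{definition}\label{D:essential}
Let $\kappa=\kappa(I,J)\in\cT$ be interior. For $i\in I$, let $\varsigma_i$ be the set of $a\in\Gamma(f)$ such that $\ell_a(e_i)=1$ and $\ell_a$ vanishes on all other generators of $\kappa$. This set is empty or a compact face (Lemma~\ref{L:zeros}). Put $I^+=\{i\in I:\varsigma_i\neq\varnothing\}$. We call $\kappa$ {\sffamily essential} if
\[
\dim\sum_{i\in I'}\varsigma_i\;\ge\;\#I'\qquad\text{for every non-empty }I'\subset I^+ .
\]
\end{definition}

A $B_1$-facet gives the simplest failure of this condition, in which some $\varsigma_i$ is a point.

\begin{thmx}\label{T:A}
For every triangulation $\cT$, there are $P_0,P_\kappa\in\sM_\kk[T]$ such that
\[
(1-\LL^{-1}T)\,Z_\mot\;=\;P_0+\sum_{\substack{\kappa=\kappa(I,J)\in\cT\\ \textup{essential}}}\frac{P_\kappa}{\prod_{\tau\in J}(1-\LL^{-\nu_\tau}T^{N_\tau})}.
\]
The same holds for $Z_\mot^{\hat\mu}$, with $P_0,P_\kappa\in\sM^{\hat\mu}_\kk[T]$.
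\end{thmx}

Quek's theorem follows by a suitable choice of $\cT$ (Proposition~\ref{P:quek}). A different choice relates essential cones to $b_{f,0}$.

\begin{definition}\label{D:adapted}
For $\eta>0$, let $\psi_\eta$ be the function on $\sigma(f)$ that is linear on each cone of $\cT$ and satisfies
\[
\psi_\eta(e_i)=0,\qquad \psi_\eta(w_\tau)=N_\tau(\alpha_\tau-\eta\alpha_\tau^2).
\]
We call $\cT$ {\sffamily adapted} if it is regular (it carries a strictly convex piecewise linear function) and $\psi_\eta$ is convex for all sufficiently small $\eta>0$.
\end{definition}

Adapted triangulations exist. Indeed, the polyhedral subdivision of $\sigma(f)$ induced by the heights above is independent of $\eta$ for small $\eta>0$, and any regular triangulation refining it is adapted.

\begin{thmx}\label{T:B}
If $\cT$ is adapted and $\kappa(I,J)\in\cT$ is essential, then $\prod_{\tau\in J}(s+\alpha_\tau)$ divides $\tilde b(s)$.
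\end{thmx}

\begin{thmx}\label{T:C}
Write $b_{f,0}(s)=\prod_\alpha(s+\alpha)^{m_\alpha}$.
\begin{enumerate}[\upshape(i)]
\item For a sufficiently divisible integer $D>0$, the products of $Z_\mot$ and of $Z_\mot^{\hat\mu}$ with $\prod_\alpha(1-\LL^{-D\alpha}T^D)^{m_\alpha}$ are polynomials in $T$.
\item $b_{f,0}(s)Z_\tg(s)$ is a polynomial.
\item Suppose $\kk$ is a number field. For all but finitely many primes $\mathfrak p$, every pole $s_\circ$ of Igusa's $\mathfrak p$-adic zeta function of $f$ at the origin has order at most the multiplicity of $\operatorname{Re}(s_\circ)$ as a root of $b_{f,0}$.
\end{enumerate}
\end{thmx}

No genericity of the coefficients is assumed beyond non-degeneracy. The polyhedron need not be simplicial or convenient, and the singularity need not be isolated.

\begin{xpar}[The method]
A triangulation defines a semistable toric degeneration of $\Aff^n$ over $t=\infty$, on which $tf$ is a regular function. The essential cones correspond to the orbits over the vertex that contain a critical point of $tf$. Theorem~\ref{T:A} is a stationary phase statement: the other orbits contribute nothing. Theorem~\ref{T:B} says that a critical point lying on $r$ components with the same candidate pole forces a root of multiplicity at least $r$. Saito's vanishing theorem produces the root, and the weight filtration on nearby cycles produces the multiplicity.

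Several ingredients have precedents. The use of toric stacks without new rays comes from \cite{Que}, which builds on \cite{BN}. Dimension conditions like Definition~\ref{D:essential} underlie the $B_2$-facets of \cite{ELT} and Selyanin's study of $B$-facets \cite{Sel}. Obtaining roots from a residue class that survives by a Kodaira-type vanishing theorem is the strategy of Loeser \cite{Loe88,Loe90}. We also use Beilinson's description of nearby cycles, and a covering trick of Kawamata and Kresch--Vistoli \cite{KV}.
\end{xpar}

\section{Tools}

\subsection{Essential cones and common zeros}

\begin{lemma}\label{L:zeros}
Let $\kappa(I,J)\in\cT$ be interior. For $i\in I^+$, the set $\varsigma_i$ is a compact face, and $g_i:=f_{\varsigma_i}/x_i$ is a polynomial in the $x_j$ with $j\notin I$. The cone is essential if and only if the $g_i$, $i\in I^+$, have a common zero in $(\CC^*)^{[n]\smallsetminus I}$.
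\end{lemma}

\begin{proof}
Let $\varnothing\ne I'\subset I^+$. Consider the face of $\Gamma(f)$ on which $\ell_a$ vanishes at all generators of $\kappa(I\smallsetminus I',J)$. No $\ell_a$ vanishes on the interior cone $\kappa(I,J)$, so $\sum_{i\in I'}a_i>0$ on this face. Its vertices are integral, so $\sum_{i\in I'}a_i\ge1$ on it. Hence the locus where equality holds is a face $C$. This face is compact, because all coordinates of $u$ are positive in the relative interior of $\kappa(I,J)$. We have $f_C=\sum_{i\in I'}x_ig_i$. Taking $I'=\{i\}$ gives the first assertion.

At a common zero in the torus of the $g_i$, $i\in I'$, the differentials $dg_i$ are independent. Otherwise, after shrinking $I'$, there is a relation $\sum_{i\in I'}\lambda_i\,dg_i=0$ with all $\lambda_i\ne0$, and $x_i=\lambda_i$ gives a singular point of $\{f_C=0\}$. At such a zero, the $dg_i$, written in the basis $\dlog x_j$, lie in the direction space of $\sum_{i\in I'}\varsigma_i$. So a common zero forces the cone to be essential.

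The same independence holds for the initial forms $\operatorname{in}(g_i)$ with respect to any weight, because $\sum x_i\operatorname{in}(g_i)$ is the polynomial of a face of $C$. Now suppose the cone is essential. Complete $(g_i)_{i\in I^+}$ to a square system by adding general polynomials of degree one. By Bertini, every initial system for a non-zero weight has finitely many solutions in the torus. These solutions are stable under a one-parameter subgroup, so there are none. By Bernstein's theorem \cite{Ber}, the number of solutions of the square system is then the mixed volume of its Newton polytopes. A mixed volume is positive when any $k$ of the polytopes have a sum of dimension at least $k$, which is the case here.
\end{proof}

\subsection{Koszul complexes of mixed Hodge modules}\label{S:hodge}

This subsection is over $\CC$ and does not involve $f$.

\begin{xpar}[Setting]\label{X:setting}
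Let $\VV$ be an affine space, $\pi$ and $\Phi$ two polynomials on $\VV$, and $v\in\VV$ a point with $\pi(v)=0$. Let $Y$ be a smooth variety of pure dimension $n+1$ with a projective morphism $p\colon Y\to W:=\PP^N\times\VV$. Write $\cA=p^*\sO(1)$, and let $Y_v$ be the fibre of $Y$ over $v$. We assume:
\begin{enumerate}[(a)]
\item $E:=\operatorname{div}(\pi)\subset Y$ is a reduced simple normal crossings divisor.
\item $p$ is finite over $\{\pi\ne0\}$.
\end{enumerate}
Let $\Omega^\bullet_\rel$ be the exterior algebra on $\Omega^1_Y(\log E)/\sO_Y\dlog\pi$, which is locally free near $E$. Let $\Crit\subset E$ be the zero locus of the section $d\Phi$ of $\Omega^1_\rel|_E$. We also assume:
\begin{enumerate}[(a)]
\item[(c)] Over some neighbourhood of $v$, the set $\Crit$ is contained in $Y_v$.
\end{enumerate}
For $k\ge1$, define complexes on $E$ by
\begin{align*}
\cK&=\bigl(\Omega^\bullet_\rel|_E\otimes\cA^{-1},\ d\Phi\wedge\bigr),\\
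\cC_k&=\bigl(\Omega^\bullet_Y(\log E)|_E\otimes\cA^{-1}\otimes\CC[\eps]/(\eps^k),\ (d\Phi+\eps\dlog\pi)\wedge\bigr).
\end{align*}
We write $H^i$ for hypercohomology after base change to $\Spec\sO_{\VV,v}$. The cohomology sheaves of $\cK$ and $\cC_k$ are supported on $\Crit$. By (c), $H^i$ of these complexes therefore equals hypercohomology with supports in $Y_v$.
\end{xpar}

\begin{proposition}\label{P:hodge}
In this setting the following hold.
\begin{enumerate}[\upshape(i)]
\item $H^{n-1}(\cK)=0$.
\item Let $Z$ be the transversal intersection of $r\ge1$ smooth divisors, each a union of components of $E$. Let $\beta$ be a global section of $\Omega^{n+1}_Y(\log E)\otimes\cA^{-1}$, and suppose that $\eps^{r-1}\beta=0$ in $H^{n+1}(\cC_k)$ for all $k$. Then, near each point of $Z\cap Y_v$, the residue of $\beta$ along $Z$ lies in $d\Phi\wedge\Omega_Z^{n-r}(\log)\otimes\cA^{-1}$.
\end{enumerate}
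Here $(\log)$ denotes logarithmic poles along the remaining components of $E$.
\end{proposition}

\begin{xpar}[Results of Saito]\label{X:saito}
We use right $\mathscr D$-modules, and the following facts about algebraic mixed Hodge modules.
\begin{enumerate}[(S1)]
\item (Laumon's formula and strictness; \cite[\S2.3]{Sai88}, see also \cite{PS}.) For $M$ in the derived category on $Y$, there is a natural isomorphism
\[
\gr^F(p_*M)\simeq Rp_*\bigl(\gr^FM\otimes^L_{\Sym T_Y}p^*\Sym T_W\bigr).
\]
\item (Vanishing and duality; \cite[2.33]{Sai90}, \cite[\S2.4]{Sai88}.) Let $M$ be a mixed Hodge module on a smooth projective variety and $\cL$ an ample line bundle. Then $\gr^F_j\DR(M)\otimes\cL$ has no hypercohomology in positive degrees. The Grothendieck dual of $\gr^F_j\DR(M)$ is $\gr^F_{-j}\DR(\mathbf DM)$.
\item (\cite[3.11]{Sai90}.) Let $j\colon U=Y\smallsetminus E\to Y$ be the inclusion. Let $\mathcal V$ be the canonical extension of an admissible variation of mixed Hodge structure on $U$ with unipotent local monodromies. The filtered $\mathscr D$-modules underlying its $j_*$ and $j_!$ are resolved by $\Omega^\bullet_Y(\log E)\otimes\mathcal V\otimes\mathscr D_Y$ and $\Omega^\bullet_Y(\log E)\otimes\mathcal V(-E)\otimes\mathscr D_Y$ respectively.
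\item (Beilinson's formula; \cite[Appendix E]{ESY}.) Let $L_k$ be the mixed Hodge module on $U$ given by the connection $(\sO_U[\eps]/(\eps^k),\,d+\eps\dlog\pi)$, where $\eps^i$ has type $(-i,-i)$. Thus $L_1=\QQ^H_U[n+1]$. For $k\gg0$, the cokernel of $j_!L_k\to j_*L_k$ is $\psi_{\pi,1}(L_1)(-1)$, and $\eps$ acts as a non-zero multiple of the logarithm of monodromy.
\item (\cite[2.14, \S4.5]{Sai90}.) Nearby cycles commute with projective direct images. If $M$ is pure of weight $w$, the weight filtration of $\psi_{\pi,1}M$ is the monodromy filtration centred at $w-1$. Proper direct images preserve bounds on weights, and $j_*$ preserves lower bounds. Every morphism from a complex of weights $\le w$ to a complex of weights $\ge w+1$ is zero.
\end{enumerate}
\end{xpar}

\begin{proof}[Proof of Proposition~\ref{P:hodge}]
\emph{Step 1: a cohomological functor.} On $Y$ and on $W$, make $\sO$ a module over $\Sym T$ by $\xi\mapsto\xi(\Phi)$, and put
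\[
\sK(M)=\gr^FM\otimes^L_{\Sym T}\sO .
\]
This is an exact functor on the derived category of mixed Hodge modules. By (S1), $\sK(p_*M)\simeq Rp_*\sK(M)$. For $M$ on $W$, set
\[
\HH^i(M)=H^i_{\PP^N\times\{v\}}\bigl(W,\sK(M)\otimes\sO(-1)\bigr).
\]
We claim that
\begin{equation}\label{E:left}
\HH^i(M)=0\quad\text{for $i<0$ and every mixed Hodge module $M$ on $W$.}
\end{equation}
Extend $\mathbf DM$ to $\PP^N\times\PP^{\dim\VV}$, apply (S2) with $\sO(1,d)$, and let $d\to\infty$. This shows that $\gr^F_j\DR(\mathbf DM)\otimes\sO(1)$ has no hypercohomology on $W$ in positive degrees. By duality for $W\to\VV$ and local duality at $v$, the complex $\gr_j^F\DR(M)\otimes\sO(-1)$ has no hypercohomology with supports in $\PP^N\times\{v\}$ in negative degrees.

The Koszul resolution of $\sO$ represents $\sK(M)$ by $\gr^FM\otimes\bigwedge^\bullet T_W$. Its differential is that of $\bigoplus_j\gr^F_j\DR(M)$ plus, up to sign, contraction with $d\Phi$. The contraction lowers $j$ by one. So $\sK(M)$ has an exhaustive increasing filtration, bounded below, with quotients $\gr^F_j\DR(M)$. This proves \eqref{E:left}. In particular, $\HH^0$ is left exact.

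Let $C_k$ be the cone of $j_!L_k\to j_*L_k$. By (S3), $\sK(C_k)\otimes\cA^{-1}\simeq\cC_k[n+1]$. Hence
\[
\HH^i(p_*C_k)=H^{n+1+i}(\cC_k).
\]

\emph{Step 2: proof of (i).} By (b), the direct image of $L_k$ on $\{\pi\ne0\}\subset W$ is a single mixed Hodge module. The complex $p_*C_k$ is the cone of the map between its two extensions across $\{\pi=0\}$, so it lies in degrees $-1$ and $0$. By \eqref{E:left}, $H^{n-1}(\cC_1)=0$.

Multiplication by $\dlog\pi$ gives an exact sequence $0\to\cK[-1]\to\cC_1\to\cK\to0$. Its connecting morphism $\partial\colon\cK\to\cK$ is therefore injective on $H^{n-1}(\cK)$. Locally, $\partial$ is multiplication by $\pm\xi(\Phi)$, where $\xi$ is a logarithmic vector field with $\xi(\pi)=\pi$. At a point of $\Crit$ we have $d\Phi=\xi(\Phi)\dlog\pi$, and taking a residue shows that $\xi(\Phi)$ vanishes there. Thus $\partial$ is nilpotent on the cohomology sheaves of $\cK$, and hence on its hypercohomology. So $H^{n-1}(\cK)=0$.

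\emph{Step 3: proof of (ii).} Take $k\gg0$, and let $\Psi$ be the cokernel in (S4). By (b), the direct image of $L_1$ on $\{\pi\ne0\}$ is a pure Hodge module of weight $n+1$. By (S4) and (S5), $p_*\Psi$ is a single mixed Hodge module, and its weight filtration is the monodromy filtration of $\eps$ centred at $n+2$. Consequently
\[
M':=\ker(\eps^{r-1}\colon p_*\Psi\to p_*\Psi(1-r))\quad\text{has weights }\le n+r.
\]

Let $Z^\circ\subset Z$ be the complement of the remaining components of $E$, and let $R$ be the direct image to $Y$ of $\QQ^H_{Z^\circ}(-r)[n+1-r]$. Both $R$ and $p_*R$ have weights $\ge n+r+1$. The composite of $j_*L_k\to j_*L_1$ with the iterated residue $j_*L_1\to R$ factors through $\Psi$, because $R$ is supported on $E$. By (S5), the composite $M'\to p_*\Psi\to p_*R$ is zero.

The image of $\beta$ in $\HH^0(p_*\Psi)$ is killed by $\eps^{r-1}$. By left exactness it comes from $\HH^0(M')$, so it maps to zero in $\HH^0(p_*R)$. By (S3),
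\[
\sK(R)\simeq(\Omega^\bullet_Z(\log),d\Phi\wedge)[n+1-r],
\]
and the map induced by $j_*L_1\to R$ is the Poincar\'e residue up to a non-zero constant. So the residue of $\beta$ has zero class in top-degree hypercohomology. Passing to stalks at points of $Y_v$ gives (ii).
\end{proof}

\section{Preliminaries and examples}

\subsection{The zeta functions as sums over $\sigma(f)$}

\begin{xpar}\label{X:formula}
For $u\in\ZZ^n_{>0}$ and $0\le h\le\varphi(u)$, put $f_{u,h}=\sum_{a\cdot u=h}c_ax^a$. This is zero unless $h=\varphi(u)$. Let $X_u(c)=\{f_{u,\varphi(u)}=c\}\subset\Gm^n$, and let $\mu_{\varphi(u)}$ act on $X_u(1)$ with weights $u$. The known formulas for non-degenerate polynomials (\cite{Gui}, \cite[Theorem 10.5]{BV}, \cite[Theorem 8.3.5]{BN}) are, up to normalization by a power of $\LL$,
\begin{align*}
Z_\mot&=\sum_{u\in\ZZ^n_{>0}}\Bigl((\LL-1)^n-[X_u(0)]\frac{1-T}{1-\LL^{-1}T}\Bigr)\LL^{-|u|}T^{\varphi(u)},\\
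Z^{\hat\mu}_\mot&=\sum_{u\in\ZZ^n_{>0}}\Bigl([X_u(1)]+[X_u(0)]\frac{\LL^{-1}T}{1-\LL^{-1}T}\Bigr)\LL^{-|u|}T^{\varphi(u)}.
\end{align*}

The equivariant class of $\{f_\varsigma=1\}$ is the same for all weights $u$ that make $f_\varsigma$ homogeneous of positive degree. To see this, split the torus as a product of two tori, with the characters of the first lying in the linear span of $\varsigma$. The $\hat\mu$-actions agree on the first factor. They act by translations on the second, and such actions do not change the class.

Infinite sums are understood as follows. We split off a factor $\LL-1$ for each variable missing from $f_\varsigma$, treat the remaining classes as independent symbols, and sum their coefficients in $\ZZ((\LL^{-1}))[[T]]$. The resulting coefficients lie in $\ZZ[\LL^{\pm1}][[T]]$, and only then do we substitute the classes. In particular we never invert $\LL-1$ in $\sM_\kk$.
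\end{xpar}

\begin{xpar}
For a function $g$ on a variety $X$, put
\[
\langle X,g\rangle=\LL[g=0]-[X],\qquad\langle X,g\rangle'=[g=0]-[g=1].
\]
In the second expression $g$ will be weighted homogeneous, and $[g=1]$ carries its $\hat\mu$-action. Define
\[
\Delta=\sum_{u\in\ZZ^n_{>0}}\ \sum_{h=0}^{\varphi(u)}\langle\Gm^n,f_{u,h}\rangle\,\LL^{-|u|}T^h,
\]
and define $\Delta'$ in the same way using $\langle\,,\rangle'$. Summing the geometric series in $h$, and using $\sum_u(\LL-1)^n\LL^{-|u|}=1$, we get
\begin{equation}\label{E:delta}
\begin{split}
(\LL-T)Z_\mot&=\LL-1-(1-T)\Delta,\\
(\LL-T)Z_\mot^{\hat\mu}&=1+\Delta-(\LL-T)\Delta'.
\end{split}
\end{equation}
\end{xpar}

\subsection{A case study}

\begin{xpar}
We recall the terminology of \cite{Que}. A {\sffamily $B_1$-facet} with apex $a$ and base direction $i$ is a facet $\tau$ with $u_{\tau,i}>0$ and at least two vertices, such that the vertex $a$ has $a_i=1$ and all other vertices have $i$-th coordinate $0$. A set $\mathbf B$ of such facets has {\sffamily consistent base directions} if base directions can be chosen so that adjacent members of $\mathbf B$ have the same one. Quek's theorem says that $-1$ and the $-\alpha_\tau$ with $\tau\in\cF\smallsetminus\mathbf B$ then form a set of candidate poles for $Z_\mot$. It follows from Theorem~\ref{T:A} and the next proposition.
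\end{xpar}

\begin{proposition}\label{P:quek}
If $\mathbf B$ has consistent base directions, there is a triangulation in which no essential cone contains a generator $w_\tau$ with $\tau\in\mathbf B$.
\end{proposition}

\begin{proof}
Call two generators of a cone neighbours if they span a two-dimensional face. Let $\tau\in\mathbf B$ have apex $a$ and base direction $i$. The vector $u_\tau$ is not a coordinate vector, so the neighbours of $w_\tau$ in $\sigma(f)$ correspond to the facets adjacent to $\tau$. Each such facet contains $a$ or lies in $\{a_i=0\}$. Therefore:
\begin{quote}
$(*)$ Every neighbour of $w_\tau$ is $e_i$ or is killed by $\ell_a$. Every neighbour coming from $\mathbf B$ has the same apex and base direction as $\tau$.
\end{quote}
Delete the generators coming from $\mathbf B$ one at a time. When a generator is deleted, any new pair of neighbours consists of two of its former neighbours. So $(*)$ persists at each stage. Triangulate the last cone, and put the deleted generators back in reverse order, joining each one to the faces visible from it. All generators of those faces are its neighbours at that stage.

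Let $\kappa$ be an interior cone containing a generator from $\mathbf B$, and let $w_\tau$ be the one that was put back last. By $(*)$, the form $\ell_a$ kills every generator of $\kappa$ other than $e_i$. Since $\kappa$ is interior, it contains $e_i$. Then $\varsigma_i$ is a compact face of $\tau$ lying in $\{a_i=1\}$ and containing $a$. So $\varsigma_i=\{a\}$, and $\kappa$ is not essential.
\end{proof}

\begin{example}
Let $f=x_1^2+x_2x_3$, which is Quek's example of inconsistent base directions. The two facets in $\cF$ give $w_1=(1,2,0,2)$ and $w_2=(1,0,2,2)$, both with $\alpha_\tau=3/2$. Take the triangulation with maximal cones $\langle e_1,e_3,w_1,w_2\rangle$ and $\langle e_1,e_2,e_3,w_1\rangle$, which is adapted. For the first cone, and for the common wall, $\varsigma_3$ is the point $(0,1,1)$. For the second cone, $I^+=\varnothing$. So the second cone is the only essential one. Thus $-3/2$ is at most a simple pole, and it is a root of $\tilde b$.
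\end{example}

\begin{example}
Let $f=x_1x_2x_3+x_1^{p_1}+x_2^{p_2}+x_3^{p_3}+x_4^2$ with $\sum1/p_i<1$. The set $\cF$ consists of three $B_1$-facets $\tau_i$, where $\tau_i$ omits $x_i^{p_i}$. They all have $\alpha_\tau=3/2$ and they share an edge, so the formulas in \ref{X:formula} allow a triple pole.

A cross-section of $\sigma(f)$ is a pyramid with apex $e_4$ over a triangular prism. Up to relabelling, every triangulation has the maximal cones
\[
\langle e_1,e_4,w_1,w_2,w_3\rangle,\quad\langle e_1,e_2,e_4,w_2,w_3\rangle,\quad\langle e_1,e_2,e_3,e_4,w_3\rangle .
\]
The first is the only interior cone containing all three $w_i$. It is not essential, since $\varsigma_1=\{(1,1,1,0)\}$. The second has $I^+=\varnothing$ and is essential. Hence the pole $-3/2$ has order at most $2$, and $(s+3/2)^2$ divides $\tilde b$.
\end{example}

\section{Proofs of the main theorems}

\subsection{Discarding the inessential cones}

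\begin{proof}[Proof of Theorem~\ref{T:A}]
By \eqref{E:delta}, it suffices to write $\Delta$ and $\Delta'$ in the asserted form. We treat $\Delta$ and indicate the additions needed for $\Delta'$. For $\kappa=\kappa(I,J)\in\cT$, let $f_\kappa$ be the sum of the terms $c_ax^a$ for which $\ell_a$ vanishes on $\kappa$. It does not involve the $x_i$ with $i\in I$. Call $\kappa$ {\sffamily positive} if all coordinates of $u$ are positive on its relative interior.

\emph{Step 1: regrouping.} A lattice point in the relative interior of $\kappa(I,J)$ can be written uniquely as
\[
p_0+\sum_{i\in I}n_ie_i+\sum_{\tau\in J}n_\tau w_\tau,\qquad n_i,n_\tau\in\ZZ_{\ge0},
\]
where $p_0=(u_0,h_0)$ has coefficients in $[0,1)$ on the $e_i$ and in $(0,1]$ on the $w_\tau$. There are finitely many such points $p_0$. Each determines the smallest cone $\kappa(I_0,J)$ containing it, and $n_i\ge1$ is required exactly for $i\in I\smallsetminus I_0$. Summing over the $n_i$ and $n_\tau$ gives
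\[
\Delta=\sum_{p_0}\frac{\LL^{\#I_0-|u_0|}\,T^{h_0}\,c(p_0)}{\prod_{\tau\in J}(1-\LL^{-\nu_\tau}T^{N_\tau})},\qquad
c(p_0)=\sum_\kappa\bigl\langle\Gm^{[n]\smallsetminus I},f_\kappa\bigr\rangle .
\]
The last sum is over the positive cones $\kappa=\kappa(I,J)\in\cT$ with $I\supset I_0$. Suppose that $J\ne\varnothing$ and that no essential cone contains all the $w_\tau$ with $\tau\in J$. It remains to show that $c(p_0)=0$.

\emph{Step 2: moving downwards.} Let $\mathbf d=(0,\dots,0,-1)$, and let $\kappa$ be a cone occurring in $c(p_0)$. Add a small positive multiple of $\mathbf d$ to a point in the relative interior of $\kappa$. The result lies in the interior of $\sigma(f)$, and in the relative interior of a cone $\kappa^+\supset\kappa$ that depends only on $\kappa$.

Fix a cone $\lambda=\kappa(I_\lambda,J_\lambda)$ of the form $\kappa^+$. It is interior and not essential. Write $\mathbf d=\sum_bd_b\,b$ in terms of the generators $b$ of $\lambda$. A face $\kappa'$ of $\lambda$ flows into $\lambda$ in this way if and only if it contains every $b$ with $d_b\le0$, and such a face is positive. Put
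\[
K=\{i\in I_\lambda\smallsetminus I_0:d_{e_i}>0\},\qquad\kappa_1=\kappa(I_\lambda\smallsetminus K,J).
\]
The cones in $c(p_0)$ with $\kappa^+=\lambda$ are then the $\kappa(I_\lambda\smallsetminus K',J)$ for $K'\subset K$. The corresponding terms add up to
\begin{equation}\label{E:cell}
\bigl\langle\Aff^K\times\Gm^{[n]\smallsetminus I_\lambda},\,f_{\kappa_1}\bigr\rangle .
\end{equation}
For $\Delta'$ the same holds with $\langle\,,\rangle'$. By \ref{X:formula}, we may use on all strata the action given by one lattice point in the relative interior of $\kappa_1$.

\emph{Step 3: the class \eqref{E:cell} vanishes.} Let $I^+$, $\varsigma_i$ and $g_i$ refer to $\lambda$. For $i\in I^+$, choose a vertex $a$ of $\varsigma_i$. On the span of $\lambda$, the form $\ell_a$ is the coefficient of $e_i$. Thus $d_{e_i}=\ell_a(\mathbf d)=1$. Moreover $\ell_a(p_0)$ is an integer, so $i\notin I_0$. Hence $I^+\subset K$.

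Now let $x^a$ be any monomial of $f_{\kappa_1}$. Then
\[
1=\ell_a(\mathbf d)=\sum_{b\notin\kappa_1}d_b\,\ell_a(b),
\]
with all $d_b>0$ and $\ell_a(b)\ge0$. If $a_i\ge1$ for some $i\in I^+$, this forces $a\in\varsigma_i$. Therefore
\[
f_{\kappa_1}=\sum_{i\in I^+}x_ig_i+g_0,
\]
where $g_0$ does not involve the $x_i$ with $i\in I^+$. By Lemma~\ref{L:zeros}, the $g_i$ have no common zero in the torus. So every level set of $f_{\kappa_1}$ is an affine bundle of rank $\#I^+-1$ over $\Aff^{K\smallsetminus I^+}\times\Gm^{[n]\smallsetminus I_\lambda}$. For the level set $\{f_{\kappa_1}=1\}$ this bundle is $\hat\mu$-equivariant, and the action on the base is diagonal. Thus \eqref{E:cell} vanishes for both $\langle\,,\rangle$ and $\langle\,,\rangle'$.
\end{proof}

\subsection{A semistable model}

From now on we work over $\CC$. Fix an adapted triangulation $\cT$, an essential cone $\kappa=\kappa(I,J)$, and a number $\alpha$ such that
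\[
J_\alpha=\{\tau\in J:\alpha_\tau=\alpha\}
\]
has $r\ge1$ elements. Let $m$ be the multiplicity of $-\alpha$ as a root of $\tilde b$. Theorem~\ref{T:B} asserts that $m\ge r$.

\begin{xpar}\label{X:model}
Choose a small rational number $\eta>0$ such that $\psi_\eta$ is convex, $2\eta\alpha<1$, and $\eta':=\eta/(1-2\eta\alpha)$ satisfies $\eta'(\alpha_\tau-\alpha)^2<1/N_\tau$ for all $\tau\in\cF$. The function
\[
\psi=\frac{\psi_\eta-(\alpha-\eta\alpha^2)h}{1-2\eta\alpha}
\]
is convex, and
\[
\psi(e_i)=0,\qquad\psi(w_\tau/N_\tau)=(\alpha_\tau-\alpha)-\eta'(\alpha_\tau-\alpha)^2 .
\]
This identity is the reason for the quadratic term in Definition~\ref{D:adapted}: one triangulation serves all $\alpha$.

Choose an integer $l>0$, divisible by all $N_\tau$, such that the numbers $\delta_\tau:=l\eta'(\alpha_\tau-\alpha)^2$ are integers. Then
\begin{equation}\label{E:small}
0\le\delta_\tau<l/N_\tau,\qquad\text{and}\qquad\delta_\tau=0\iff\alpha_\tau=\alpha .
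\end{equation}
\end{xpar}

\begin{xpar}
Use the lattice $\ZZ^n\times l\ZZ$, and mark the rays of $\cT$ by the vectors $e_i$ and $b_\tau=(l/N_\tau)w_\tau$. The characters are the monomials $x^at^k$ with $a\in\ZZ^n$ and $k\in\frac1l\ZZ$. The order of such a monomial along $(u,h)$ is $a\cdot u-kh$.

Let $B$ be the affine toric variety of $\sigma(f)$, and $v$ its torus-fixed point. Let $\sX\to B$ be the smooth toric Deligne--Mumford stack of the marked fan $\cT$ \cite{BCS}. Its coarse space is projective over $B$, since $\cT$ is regular. A maximal cone gives a chart $\Aff^{n+1}\to\sX$, with one coordinate $z_i$ or $z_\tau$ for each marked vector. The orbits lying over $v$ are those of the interior cones.

The functions $x_i$, $\pi=t^{-1/l}$ and $F=tf$ are regular on $B$ and vanish at $v$. On $\sX$, the divisor of $\pi$ is the reduced divisor $E=\sum_\tau E_\tau$. In both $\sX$ and $B$, the locus $\{\pi\ne0\}$ is $\Aff^n\times\Gm$. Put
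\[
A=\sum_\tau\psi(b_\tau)E_\tau,\qquad\omega=t^\alpha dx_1\wedge\dots\wedge dx_n,\qquad\beta=\dlog\pi\wedge\omega .
\]
Since $\psi$ is convex, a positive multiple of $A$ is globally generated. As a logarithmic form, $\beta$ has order $l(\alpha_\tau-\alpha)=\psi(b_\tau)+\delta_\tau$ along $E_\tau$. Therefore
\begin{equation}\label{E:beta}
\beta\text{ is a section of }\Omega^{n+1}_\sX(\log E)(-A)\text{ with divisor }\sum_\tau\delta_\tau E_\tau .
\end{equation}
Contracting $\beta$ with $\pi\partial_\pi$ shows that $\omega$ is a section of $\Omega^n_\sX(\log E)(-A)$.

Finally, choose general $\gamma_1,\dots,\gamma_n\in\CC$, and set
\[
G=\sum_i\gamma_ix_i^2,\qquad\Phi=F+G .
\]
The term $G$ allows us to handle non-isolated singularities.
\end{xpar}

\begin{lemma}\label{L:critical}\
\begin{enumerate}[\upshape(i)]
\item If an orbit $O\subset E$ does not lie over $v$, then $0$ is not a critical value of $\Phi|_O$.
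\item Let $Z=\bigcap_{\tau\in J_\alpha}E_\tau$. There is a point $y$ in the orbit $O_\kappa$ near which the residue of $\beta$ along $Z$ does not lie in $d\Phi\wedge\Omega^{n-r}_Z(\log)(-A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $(u,h)$ lie in the relative interior of the cone of $O$. Then $h>0$, and
\[
\Phi|_O=t\sum_{a\cdot u=h}c_ax^a+\sum_{u_i=0}\gamma_ix_i^2 .
\]
If some $u_i$ is zero, the claim follows from Bertini's theorem. Otherwise $h=\varphi(u)$, since the cone is not interior. Then $\Phi|_O=tf_\varsigma$ for a compact face $\varsigma$, and non-degeneracy applies.

(ii) Work in the chart of a maximal cone containing $\kappa$. Every monomial of $\Phi$ vanishes on $O_\kappa$. Hence so do all the $z_\tau\partial\Phi/\partial z_\tau$, and the $\partial\Phi/\partial z_i$ with $i\notin I$. For $i\in I$, the restriction of $\partial\Phi/\partial z_i$ to $O_\kappa$ is $tf_{\varsigma_i}/z_i$ if $i\in I^+$, and zero otherwise. By Lemma~\ref{L:zeros}, all these functions vanish at some point $y\in O_\kappa$.

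Let $\mathfrak j$ be the ideal of functions $\xi(\Phi)$ on the chart of $Z$, where $\xi$ runs over the vector fields on $Z$ that are logarithmic along the remaining $E_\tau$. We have shown that $\mathfrak j$ vanishes at $y$. By \eqref{E:beta}, we must prove that $z^\delta=\prod z_\tau^{\delta_\tau}$ does not lie in the stalk $\mathfrak j_y$. This monomial is non-zero on $Z$, by \eqref{E:small}.

Let $H$ be the finite diagonal group acting on the chart whose invariant Laurent monomials are the $x^at^k$ with $k\in\ZZ$. It fixes $\Phi$. Suppose that $z^\delta\in\mathfrak j_y$. The ideal $(\mathfrak j:z^\delta)$ is $H$-stable and does not vanish at $y$, so it contains an invariant function $\phi$ with $\phi(y)\ne0$. Write $\phi z^\delta=\xi(\Phi)$. After projecting, we may assume that $z^{-\delta}\xi$ is invariant.

In an invariant monomial, the exponent of $z_\tau$ is a multiple of $l/N_\tau$. In the logarithmic coefficients of $z^{-\delta}\xi$, this exponent is at least $-\delta_\tau>-l/N_\tau$, so it is non-negative. Thus $z^{-\delta}\xi$ is itself a regular logarithmic vector field. It follows that $\phi\in\mathfrak j$, which contradicts $\phi(y)\neq0$.
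\end{proof}

We now pass from the stack to a variety. Embed $B$ in an affine space $\VV$, and extend $\pi$ and $\Phi$ to polynomials on $\VV$.

\begin{lemma}\label{L:cover}
There is a finite flat cover $Y\to\sX$ by a smooth variety, \'etale over $y$, and a morphism $p\colon Y\to\PP^N\times\VV$ over $\VV$, such that $p^*\sO(1)$ is the pull-back of $\sO(A)$ and the assumptions of \ref{X:setting} hold.
\end{lemma}

\begin{proof}
Consider the line bundle $\sO(A)$, together with the line bundles of all toric prime divisors twisted by a sufficiently ample bundle from the coarse space. Choose $d$ such that the $d$-th power of each of these bundles descends to a globally generated bundle on the coarse space. Take $n+2$ general sections of each $d$-th power, and let $Y$ be obtained by adjoining $d$-th roots of all these sections.

By Bertini's theorem, the branch divisors miss $y$, and they form a simple normal crossings divisor together with the toric boundary. Hence $Y$ is smooth, it is \'etale over $y$, and $E$ pulls back to a reduced simple normal crossings divisor. The adjoined roots generate each of our line bundles on $Y$. A stabilizer of $\sX$ acts faithfully on the direct sum of their fibres, so $Y$ has trivial stabilizers. Being finite over the coarse space, $Y$ is a scheme that is projective over $B$. The roots generating $\sO(A)$ define $p$. It is finite over $\{\pi\ne0\}$, where $\sX\to B$ is an isomorphism.

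It remains to check (c). Stratify $E\subset\sX$ by the orbits and the intersections of the branch divisors. Let $S\subset Y$ be the reduced preimage of a stratum; it is \'etale over that stratum. By Bertini's theorem, the branch divisors are transversal to the smooth zero loci in Lemma~\ref{L:critical}(i). So $0$ is not a critical value of $\Phi|_S$ unless $S$ lies over $v$. A point of $\Crit\cap S$ is a critical point of $\Phi|_S$. There are finitely many critical values, and $\Phi(v)=0$. Removing from $\VV$ the level sets of the non-zero critical values gives the required neighbourhood.
\end{proof}

\subsection{From the functional equation to multiplicities}

\begin{xpar}
Let $\hbar$ be a variable, and put $\mathcal R=\sO_{B,v}[\hbar]$. Let $\Omega^j$ be the module of $j$-forms in $dx_1,\dots,dx_n$ with coefficients in $\mathcal R[\pi^{-1}]$. On these modules we have the operators
\[
\nabla=\hbar\,d_x+d_x\Phi\wedge,\qquad\Theta=\hbar\,t\partial_t+F .
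\]
They are the conjugates of $\hbar d_x$ and $\hbar t\partial_t$ by $e^{\Phi/\hbar}$, so they commute. Let $\mathfrak q\subset\mathcal R$ be the ideal of functions that vanish on $E_\tau$ for every $\tau\in\cF$ with $\alpha_\tau=\alpha$. It contains $\pi$. The operator $\Theta$ preserves $\mathcal R\omega$ and $\mathfrak q\omega$.
\end{xpar}

\begin{lemma}\label{L:equation}
For some $M\ge0$, we have $\hbar^M\Theta^m\omega\in\nabla\Omega^{n-1}+\mathfrak q\omega$.
\end{lemma}

\begin{proof}
The polynomials $Q\in\CC[\Theta,\hbar]$ with $Q\omega\in\nabla\Omega^{n-1}+\mathfrak q\omega$ form an ideal $\mathfrak I$. We exhibit two elements of it.

First, evaluate \eqref{E:b} at $s=k\in\ZZ_{\ge0}$, multiply by $t^k/(k+1)!$, and sum over $k$. With $\theta=t\partial_t$, this gives
\[
\tilde b(\theta)e^{tf}=P(\theta)\,t^{-1}(e^{tf}-1)=P(\theta)\,t^{-1}e^{tf}.
\]
The last equality holds because \eqref{E:b} at $s=-1$ says $P(-1)\cdot1=0$. Replace $t$ by $t/\hbar$, multiply by $e^{G/\hbar}\omega$, and integrate by parts in $x$. Writing $P(s)=\sum_k s^kP_k$, with adjoints $P_k^*$, we obtain
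\[
\tilde b(\Theta/\hbar-\alpha)\,\omega\equiv\sum_k(\Theta/\hbar-\alpha)^k\Bigl(\hbar\,t^{-1}e^{-G/\hbar}P_k^*(e^{G/\hbar})\,\omega\Bigr)
\]
modulo $\nabla\Omega^{n-1}[\hbar^{-1}]$. Here $e^{-G/\hbar}P_k^*(e^{G/\hbar})$ lies in $\sO_{\Aff^n,0}[\hbar^{-1}]$, and $t^{-1}=\pi^l$ lies in $\mathfrak q$. After clearing powers of $\hbar$, we find an element $\hbar^{M_1}\Theta^mQ\in\mathfrak I$, where $Q$ is homogeneous and not divisible by $\Theta$.

Second, let $\tau\in\cF$ satisfy $\alpha_\tau=\alpha$. Put
\[
\xi_\tau=\frac1{N_\tau}\sum_iu_{\tau,i}\,x_i\partial_{x_i},\qquad\zeta_\tau=\xi_\tau-t\partial_t,
\]
and let $D_\tau=\nabla\circ\iota_{\xi_\tau}$ on $\Omega^n$. In a chart meeting $E_\tau$ we have $\zeta_\tau=\frac1lz_\tau\partial_{z_\tau}$. So $\zeta_\tau$ vanishes along $E_\tau$, and it is tangent to all toric divisors. Since $\alpha_\tau=\alpha$, the form $\omega$ has weight zero for $\zeta_\tau$, and therefore
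\[
(D_\tau-\Theta)(\phi\,\omega)=\bigl(\hbar\,\zeta_\tau(\phi)+\zeta_\tau(\Phi)\phi\bigr)\omega\qquad\text{for }\phi\in\mathcal R .
\]
The coefficient on the right vanishes on $E_\tau$, and on every $E_{\tau'}$ on which $\phi$ vanishes. Thus $\prod_{\alpha_\tau=\alpha}(D_\tau-\Theta)\,\omega\in\mathfrak q\omega$. Each $D_\tau$ commutes with $\Theta$ and takes values in $\nabla\Omega^{n-1}$. Expanding the product shows that $\Theta^{M_2}\in\mathfrak I$ for some $M_2$.

The ideal $(Q,\Theta^{M_2})$ contains a power of $\hbar$. Hence $\hbar^M\Theta^m\in\mathfrak I$ for some $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
Pull everything back to the variety $Y$ of Lemma~\ref{L:cover}, and base change to $\Spec\sO_{\VV,v}$. Every point now specializes to a point of $E$, so $\Omega^\bullet_\rel$ is locally free. Since $A$ is supported on $E$, we have a complex
\[
\cD=\bigl(\Omega_\rel^\bullet(-A)[\hbar],\ \hbar\,d+d\Phi\wedge\bigr),\qquad\text{with}\quad\cD/(\pi,\hbar)=\cK .
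\]
Proposition~\ref{P:hodge}(i) and induction on $k$ give $H^{n-1}(\cD/(\pi,\hbar^k))=0$ for all $k$. The long exact sequences then show, for all $k$:
\begin{enumerate}[(1)]
\item $\pi$ is injective on $H^n(\cD/\hbar^k)$;
\item $\hbar^k\colon H^n(\cK)\to H^n(\cD/(\pi,\hbar^{k+1}))$ is injective.
\end{enumerate}

By Lemma~\ref{L:equation}, we can write $\hbar^M\Theta^m\omega-\chi=\nabla\vartheta$ with $\chi\in\mathfrak q\omega$ and $\vartheta\in\Omega^{n-1}$. The left-hand side is a section of $\cD^n$. For $c\gg0$, the form $\pi^c\vartheta$ is a section of $\cD^{n-1}$. By (1), the left-hand side therefore has zero class in $H^n(\cD/\hbar^{M+1})$.

The section $\chi$ vanishes on every component of $E$. On those with $\alpha_\tau=\alpha$ this holds by the definition of $\mathfrak q$, and on the others it holds by \eqref{E:small} and \eqref{E:beta}. So $\chi$ is divisible by $\pi$ in $\cD^n$. Also $\Theta^m\omega\equiv F^m\omega$ modulo $\hbar$. Reducing modulo $\pi$ and applying (2), we conclude that
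\[
F^m\omega=0\quad\text{in }H^n(\cK).
\]

Multiplication by $\dlog\pi$ is a morphism of complexes $\cK[-1]\to\cC_k$, so $F^m\beta=0$ in $H^{n+1}(\cC_k)$. On the other hand,
\[
(d\Phi+\eps\dlog\pi)\wedge\omega=(\eps-lF)\beta .
\]
Hence $\eps^m\beta=(lF)^m\beta=0$ in $H^{n+1}(\cC_k)$ for every $k$.

If $m\le r-1$, then Proposition~\ref{P:hodge}(ii) applies to $\beta$ and the preimage of $Z$. At a point of $Y$ above $y$, where the cover is \'etale, its conclusion contradicts Lemma~\ref{L:critical}(ii). Therefore $m\ge r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:C}]
Apply Theorem~\ref{T:A} to an adapted triangulation. By Theorem~\ref{T:B}, the polynomial $(s+1)\prod_{\tau\in J}(s+\alpha_\tau)$ divides $b_{f,0}(s)$ for each essential cone $\kappa(I,J)$. If $N_\tau$ divides $D$, then $1-\LL^{-\nu_\tau}T^{N_\tau}$ divides $1-\LL^{-D\alpha_\tau}T^D$ in $\ZZ[\LL^{\pm1},T]$. This proves (i).

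For (ii), apply the virtual Poincar\'e polynomial to the identity in Theorem~\ref{T:A}. Substitute $\LL=e^z$ and $T=e^{-sz}$, and expand as a Laurent series in $z$ over $\QQ(s)$. The factor $1/(1-\LL^{-\nu}T^N)$ becomes $1/(z(Ns+\nu))$ times an element of $\QQ[s][[z]]$. So every coefficient of the expansion of $Z_\mot$ becomes a polynomial after multiplication by $b_{f,0}(s)$. The constant coefficient is $Z_\tg(s)$, as one sees from the formulas for the two zeta functions on an embedded resolution.

For (iii), express $Z_\mot$ through an embedded resolution and clear denominators in (i). This gives finitely many identities in $\sM_\kk$. For almost all $\mathfrak p$, counting points over the residue field turns them into the corresponding identity for Igusa's zeta function, by Denef's formula \cite{Den}. If $q$ is the size of the residue field, the zeros of $1-q^{-D(s+\alpha)}$ are simple and have real part $-\alpha$. This proves (iii).
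\end{proof}

\section{Further remarks and future directions}

\subsection{Jordan blocks and ideals}

\begin{corollary}
Suppose that $-\alpha$ is a pole of order $r$ of $Z_\tg(s)$, and put $\lambda=\exp(-2\pi\sqrt{-1}\alpha)$. Then, on every neighbourhood of the origin, the $(r-1)$-st power of the logarithm of the unipotent part of monodromy is non-zero on the perverse sheaf $\psi_{f,\lambda}\CC[n-1]$.
\end{corollary}

\begin{proof}
The multiplicity of $-\alpha$ as a root of the Bernstein--Sato polynomial is at most the nilpotency index of that operator; see \cite[\S1]{LY}. Apply Theorem~\ref{T:C}(ii).
\end{proof}

\begin{corollary}
Let $\mathfrak a=(f_1,\dots,f_k)$ be an ideal vanishing at the origin, and suppose that $g=\sum_jy_jf_j(x)$ is a non-degenerate polynomial in $n+k$ variables. Then the product of the local Bernstein--Sato polynomial $b_{\mathfrak a,0}(s)$ and the local topological zeta function $Z_{\tg,\mathfrak a}(s)$ is a polynomial.
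\end{corollary}

\begin{proof}
Musta\c t\u a \cite{Mus} proved that $b_g(s)=(s+1)b_{\mathfrak a}(s)$, where $b_{\mathfrak a}$ is taken on an open set $U\subset\Aff^n$ and $b_g$ on $U\times\Aff^k$. Hence $b_{g,0}$ divides $(s+1)b_{\mathfrak a,0}$. The product of a log resolution of $\mathfrak a$ with $\Aff^k$ is an embedded resolution of $g$. Its one additional component has numerical datum $(1,1)$ and contains the whole fibre over the origin. So the local topological zeta function of $g$ is $Z_{\tg,\mathfrak a}(s)/(s+1)$. Apply Theorem~\ref{T:C}(ii) to $g$.
\end{proof}

\subsection{What remains open}

\begin{xpar}[Exact orders]
Theorem~\ref{T:A} gives upper bounds. The contributions of essential cones may still cancel, and we do not determine the exact order of each pole.
\end{xpar}

\begin{xpar}[Degenerate polynomials]
We do not prove the conjecture for arbitrary $f$. Proposition~\ref{P:hodge} makes no use of toric geometry. What non-degeneracy provides is a single model with two properties. It is semistable as a stack, so that stationary phase controls the zeta function. It also carries the semiample divisor $A$, so that Saito's vanishing theorem applies. We do not know how to construct a model with both properties in general.
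\end{xpar}

\begin{thebibliography}{99}

\bibitem{Ber} D.~N.~Bernstein, \emph{The number of roots of a system of equations}, Funct. Anal. Appl. \textbf{9} (1975).

\bibitem{BV} B.~Bories and W.~Veys, \emph{Igusa's $p$-adic local zeta function and the monodromy conjecture for non-degenerate surface singularities}, Mem. Amer. Math. Soc. \textbf{242} (2016).

\bibitem{BCS} L.~Borisov, L.~Chen and G.~Smith, \emph{The orbifold Chow ring of toric Deligne--Mumford stacks}, J. Amer. Math. Soc. \textbf{18} (2005).

\bibitem{BN} E.~Bultot and J.~Nicaise, \emph{Computing motivic zeta functions on log smooth models}, Math. Z. \textbf{295} (2020).

\bibitem{Den} J.~Denef, \emph{On the degree of Igusa's local zeta function}, Amer. J. Math. \textbf{109} (1987).

\bibitem{DL92} J.~Denef and F.~Loeser, \emph{Caract\'eristiques d'Euler--Poincar\'e, fonctions z\^eta locales et modifications analytiques}, J. Amer. Math. Soc. \textbf{5} (1992).

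\bibitem{DL01} J.~Denef and F.~Loeser, \emph{Geometry on arc spaces of algebraic varieties}, European Congress of Mathematics, Vol.~I, Progr. Math. \textbf{201}, 2001.

\bibitem{ESY} H.~Esnault, C.~Sabbah and J.-D.~Yu, \emph{$E_1$-degeneration of the irregular Hodge filtration}, with an appendix by M.~Saito, J. reine angew. Math. \textbf{729} (2017).

\bibitem{Est} A.~Esterov, \emph{The monodromy conjecture for high-order poles, and norms of residue antiderivatives}, arXiv:2610.22111.

\bibitem{ELT} A.~Esterov, A.~Lemahieu and K.~Takeuchi, \emph{On the monodromy conjecture for non-degenerate hypersurfaces}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem{Gui} G.~Guibert, \emph{Espaces d'arcs et invariants d'Alexander}, Comment. Math. Helv. \textbf{77} (2002).

\bibitem{Kas} M.~Kashiwara, \emph{$B$-functions and holonomic systems}, Invent. Math. \textbf{38} (1976).

\bibitem{KV} A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004).

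\bibitem{LPS} M.~Larson, S.~Payne and A.~Stapledon, \emph{The local motivic monodromy conjecture for simplicial nondegenerate singularities}, arXiv:2209.03553.

\bibitem{LV} A.~Lemahieu and L.~Van Proeyen, \emph{Monodromy conjecture for nondegenerate surface singularities}, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem{Loe88} F.~Loeser, \emph{Fonctions d'Igusa $p$-adiques et polyn\^omes de Bernstein}, Amer. J. Math. \textbf{110} (1988).

\bibitem{Loe90} F.~Loeser, \emph{Fonctions d'Igusa $p$-adiques, polyn\^omes de Bernstein, et poly\`edres de Newton}, J. reine angew. Math. \textbf{412} (1990).

\bibitem{LY} A.~C.~L\H{o}rincz and R.~Yang, \emph{Filtrations on $\mathscr D$-modules and multiplicities of roots of Bernstein--Sato polynomials}, arXiv:2609.05215.

\bibitem{MTV} A.~Melle-Hern\'andez, T.~Torrelli and W.~Veys, \emph{On `maximal' poles of zeta functions, roots of $b$-functions and monodromy Jordan blocks}, J. Topol. \textbf{2} (2009).

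\bibitem{Mus} M.~Musta\c t\u a, \emph{Bernstein--Sato polynomials for general ideals vs.\ principal ideals}, Proc. Amer. Math. Soc. \textbf{150} (2022).

\bibitem{NX} J.~Nicaise and C.~Xu, \emph{Poles of maximal order of motivic zeta functions}, Duke Math. J. \textbf{165} (2016).

\bibitem{PS} M.~Popa and C.~Schnell, \emph{Generic vanishing theory via mixed Hodge modules}, Forum Math. Sigma \textbf{1} (2013).

\bibitem{Que} M.~H.~Quek, \emph{Around the motivic monodromy conjecture for non-degenerate hypersurfaces}, arXiv:2208.02566.

\bibitem{Sai88} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988).

\bibitem{Sai90} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990).

\bibitem{Sel} F.~Selyanin, \emph{$B$-facets in dimension 4}, arXiv:2509.19118.

\end{thebibliography}

\end{document}
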